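# Minimum Hellinger distance fitting of Gaussian mixtures in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Robust fitting of a mixture of $K$ multivariate Gaussian components is studied when the data come from an arbitrary distribution near the model. For fixed $K$, a weighted estimator is constructed in time polynomial in the dimension. It returns a Gaussian mixture whose Hellinger distance from the data distribution is at most $1+\gamma$ times the smallest possible one, plus any prescribed error. The membership probabilities must be bounded below, and the smallest distance must lie under a threshold that does not depend on the dimension. Means and covariances are unrestricted, and no separation is required. The estimator also nearly minimizes a wide class of disparities, and a final correction makes it fully efficient at the model. A statistical query lower bound shows that the condition on the membership probabilities cannot be dropped.

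## 1 Introduction

Model based clustering describes a sample $y_1,\dots,y_n\in\mathbb R^p$ by a density
$$M(y)=\sum_{j=1}^K\pi_j\,\phi_p(y;\mu_j,\Sigma_j).$$
The distribution $P$ that generated the sample is rarely of this form. Some observations are gross outliers, and the genuine ones are only approximately normal. The Hellinger distance
$$H(P,M)=\|\sqrt P-\sqrt M\|_{L^2}$$
measures both kinds of departure. Beran (1977) showed that minimizing it reconciles robustness with full efficiency. Lindsay (1994) extended the idea to other disparities, and Markatou, Basu and Lindsay (1998) turned it into weighted likelihood.

For mixtures, these methods were developed by Cutler and Cordero-Braña (1996), Markatou (2000) and Ho, Nguyen and Ritov (2020). They rely on a kernel estimate of $P$, which deteriorates quickly as $p$ grows. Greco and Agostinelli (2018) avoid the multivariate kernel by weighting the EM algorithm through Mahalanobis distances. Their procedure depends on a bandwidth and on the choice among several roots, and no bound on its error is available.

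The $\rho$-estimators of Baraud and Birgé (2018), applied to mixtures by Lecestre (2023), need no kernel. They attain the smallest Hellinger distance up to a constant factor and a sampling error, but no polynomial time algorithm for them is known in high dimension.

Polynomial time is available with weaker guarantees. If $P$ is within total variation $\xi$ of a mixture, Bakshi et al. (2022) fit a mixture with error $\xi^{c_K}$. For well conditioned components with probabilities bounded below, Liu and Moitra (2022) reach $\xi\,\mathrm{polylog}(1/\xi)$ with an estimate outside the model. When the Hellinger distance to the model is $\eta$, the better of these bounds gives a Hellinger error of about $\sqrt\eta$. Robust Hellinger bounds in polynomial time have recently been obtained for univariate mixtures (Compton and Li, 2026) and for a single Gaussian (Arulandu et al., 2026). He and Cheng (2026) attain the optimal rate for correctly specified location mixtures. Another recent preprint (arXiv:2612.38154) leaves the model, and fits squared polynomials around crude Gaussian estimates.

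Here we show that the minimum Hellinger distance fit can be approximated arbitrarily well in polynomial time. Let $\mathcal M_{K,a}$ be the set of mixtures of at most $K$ nonsingular Gaussians with all $\pi_j\ge a$. We compute $\hat M\in\mathcal M_{K,a}$ such that
$$H(P,\hat M)\le(1+\gamma)\inf_{M\in\mathcal M_{K,a}}H(P,M)+\varepsilon \tag{1}$$
whenever the infimum is below a constant that does not depend on $p$. Nothing else is assumed about $P$. To our knowledge, even a constant factor was not previously available in polynomial time for $K=2$. In total variation, no constant factor is achievable by efficient statistical query algorithms, already for $K=1$ (Diakonikolas, Kane and Stewart, 2017).

Several ingredients come from earlier work:

- We initialize with the algorithm of Bakshi et al. (2022), who also recover covariances up to low rank from random contractions of moments.
- Polynomial multiples of Gaussians and the differential operator in Lemma 3 are from Liu and Moitra (2022).
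- Weights defined by a spectral constraint go back to Diakonikolas et al. (2016); see also Zhu, Jiao and Steinhardt (2020).
- He and Cheng (2026) control projected means through a positive second moment, much as we control covariances.
- Directions are extracted from a residual by Diakonikolas et al. (2025).

The main new ingredient is Proposition 1. It fits moments within a factor arbitrarily close to one, even when the components cannot be identified to that accuracy.

Section 2 collects the background. The algorithm and its steps are studied in Section 3. Inequality (1) and its consequences are proved in Section 4, and Section 5 shows what goes wrong with very small clusters.

## 2 Background

Distributions are identified with their densities with respect to a measure that dominates both $P$ and Lebesgue measure. We fix $K$ and $a$, and put $D=4^K$. The constants $c,C>0$ never depend on $p$, $P$ or $\varepsilon$. The constant $C_K$ depends only on $K$, and $O(\cdot)$ hides absolute constants. Time is counted in operations on real numbers, with the usual routines for eigenvectors, semidefinite programs and Gaussian simulation.

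Let $\mathcal F$ be the space of real polynomials of degree at most $D$ in $z\in\mathbb R^p$. We make the monomials orthogonal, with $\|z^\alpha\|^2=\alpha!$. This norm is rotation invariant. Truncation at degree $u$ is written $[\,\cdot\,]_{\le u}$. We use three standard facts; for the Hermite calculus see Janson (1997).

**(P1)** If $Z$ is a standard complex Gaussian vector, then $\|f\|^2=E|f(Z)|^2$. Also $\sum_i\|\partial_if\|^2\le D\|f\|^2$ on $\mathcal F$. Multiplication, as a linear map on the tensor product of the forms of degrees $u$ and $v$, has norm at most $\binom{u+v}{u}^{1/2}$.

**(P2)** Fix a Gaussian $G$ and coordinates in which it is standard. Replacing $z^\alpha$ by the Hermite polynomial $\mathrm{He}_\alpha(y)$ is an isometry $f\mapsto\tilde f$ into $L^2(G)$. For $r\ge2$ and $\deg f\le u$, we have $\|\tilde f\|_{L^r(G)}\le(r-1)^{u/2}\|f\|$.

The *parameter* of $G'=N(\mu,I+A)$ relative to $G$ is $q=\mu^Tz+z^TAz/2$. Suppose that $\|q\|$ or $H(G,G')$ is below an absolute constant. Then the two are comparable up to absolute factors, $G'/G$ corresponds to the series $e^q$, and $E_G(G/G')^4\le2$. These claims follow by diagonalizing $A$.

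**(P3)** (Carbery and Wright, 2001.) A nonzero polynomial $f$ of degree at most $D$ satisfies $G(|f|\le t\|f\|_{L^2(G)})\le CDt^{1/D}$ for every Gaussian $G$.

We also need a rough initial fit. Let $P$ be within total variation $\xi$ of a mixture $M^*$ of at most $K$ Gaussians. Bakshi et al. (2022, parameter recovery theorem) compute, with sample size and time $(p/\xi)^{C_K}$, a mixture $M^0$ of at most $K$ Gaussians with the following property, with high probability. Apart from components of total probability $C\xi^c$, the components of $M^*$ split into groups. Each group is within $C\xi^c$ of one component of $M^0$, both in total variation and in total probability. Their running time is also polynomial in the bit size of the parameters, a dependence that we inherit and suppress.

Let $\mathcal W$ be the Wasserstein distance between mixing distributions, with $H$ as the distance between components. Then, for any fixed $\alpha>0$,
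$$\mathcal W(M^0,M^*)\le\alpha \tag{2}$$
once $H(P,M^*)$ is below a constant depending on $K$ and $\alpha$. We raise the success probability to $1-\varepsilon$ by repeating the algorithm and keeping the output with the smallest median $\mathcal W$-distance to the others.

## 3 Weighted minimum distance mixture modeling

A *reference mixture with separation $\sigma$* is a mixture $B=\sum_{g=1}^mW_gG_g$ with $m\le K$, $W_g\ge a/2$ and $H(G_g,G_{g'})\ge\sigma$ for $g\ne g'$. For small $\rho$, let $\mathcal N(\rho)$ consist of the mixtures in $\mathcal M_{K,a}$ whose components split into groups $g=1,\dots,m$ such that:

- each component $j$ of group $g$ has a parameter $q_j$ relative to $G_g$ with $\|q_j\|\le\rho$;
- the total probability of group $g$ is within $\rho$ of $W_g$.

Components in the same group may be arbitrarily close to each other. The moments of such a mixture are collected in
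$$\Phi(M)=\Big(\Big[\sum_{j\in g}\pi_je^{q_j}\Big]_{\le D}\Big)_{g\le m}\in\mathcal F^m,$$
and $\Phi(B)=(W_g)_{g\le m}$.

For $F\in\mathcal F^m$, put $\iota F=\sum_g\tilde F_gG_g/B$. The functions $\iota F$ form a subspace of $L^2(B)$ of dimension $d\le K(p+1)^D$. Let $\psi=(\psi_1,\dots,\psi_d)^T$ be an orthonormal basis of it. Define the linear map $L$ by $\iota F=(LF)^T\psi$, and put $|||F|||=|LF|$. Norms in $L^r(B)$ are written $\|\cdot\|_r$.

Given a small constant $\theta$, the algorithm has three steps.

1. **Initialization.** From one part of the sample, compute $M^0$ and then $B$ as in Lemma 1.

2. **Soft-trimming.** On the remaining observations $y_1,\dots,y_n$, maximize $\sum_iw_i$ over $w\in[0,1]^n$ subject to
$$\frac1n\sum_iw_i\psi(y_i)\psi(y_i)^T\preceq(1+\theta^2)I. \tag{3}$$
Solve this program to within $n\varepsilon^2$, and put $\bar\psi=n^{-1}\sum_iw_i\psi(y_i)$.

3. **Fitting.** Start from $M_0=B$. Define $T_t\in\mathcal F^m$ by
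$$LT_t=L\Phi(M_t)+\bar\psi-E_{M_t}\psi,$$
and obtain $M_{t+1}$ by applying Proposition 1 to $T_t$. Stop after $\lceil\log_2(1/\varepsilon)\rceil$ iterations, and call the result $\hat M$.

The weights require neither a bandwidth nor a trimming level. If a step cannot be carried out, the algorithm returns $N(0,I)$.

The integrals defining $\psi$ and $E_M\psi$ are taken under known mixtures. By Lemma 4, their integrands have bounded variance and the relevant Gram matrix is well conditioned. Simulation therefore gives them to accuracy $\varepsilon^2/d^2$ in polynomial time. Such errors are absorbed below, and we treat the integrals as exact.

### 3.1 The reference mixture

**Lemma 1.** *Let $\rho(\cdot)$ be a positive function on $(0,1]$. There are $\alpha>0$ and a finite set of values of $\sigma$ with the following property. If $M^*\in\mathcal M_{K,a}$ and (2) holds, then from $M^0$ one can compute a value $\sigma$ in this set and a reference mixture with separation $\sigma$ for which $M^*\in\mathcal N(\rho(\sigma))$.*

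*Proof.* Choose $1=\sigma_0>\dots>\sigma_{K^2}$ with $\sigma_{i+1}\le c\min(\sigma_i,\rho(\sigma_i))$, for a small absolute constant $c$. Take $\sqrt\alpha=\min(\sigma_{K^2},a/(4K))$. In an optimal coupling of the mixing distributions, at most $\sqrt\alpha$ of the mass moves farther than $\sqrt\alpha$.

Keep the components of $M^0$ with probability at least $a/(2K)$. The others have total probability less than $a/2$. Hence every true component is within $\sqrt\alpha$ of a kept one, and every kept component is within $\sqrt\alpha$ of a true one.

Some interval $(\sigma_{i+1},\sigma_i]$ contains no distance between kept components. Being within $\sigma_{i+1}$ is then an equivalence relation on them. Let the $G_g$ be representatives of its classes, and put $\sigma=\sigma_i$. Every true component is within $2\sigma_{i+1}$ of exactly one $G_g$, and every $G_g$ is matched in this way.

Let $W_g$ be the mass of the components of $M^0$ whose nearest representative is $G_g$. Coupled pairs at distance at most $\sqrt\alpha$ have the same nearest representative. So $W_g$ is within $\sqrt\alpha$ of the true probability of group $g$, which is at least $a$. Now apply (P2). ∎

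### 3.2 Local behavior of the model

The first lemma separates different groups. The second controls cancellation inside a group.

**Lemma 2.** *There is $c=c(K,\sigma)>0$ such that, for any $m\le2K$ Gaussians at pairwise distance at least $\sigma$ and any polynomials $f_g$ of degree at most $D$,*
$$\int\Big|\sum_gf_gG_g\Big|\ge c\max_g\|f_g\|_{L^2(G_g)}.$$

*Proof.* We first note a consequence of (P3) and Chebyshev's inequality. If $\int\min(G,G')$ is bounded below, the norms of $L^2(G)$ and $L^2(G')$ are equivalent on polynomials of degree at most $D$, uniformly in $p$.

Suppose that the lemma fails. Take a sequence of examples, in varying dimensions, in which the integral tends to zero and the maximum is $\|f_1\|_{L^2(G_1)}=1$. Pass to a subsequence along which $m$ is fixed and each $o_g=\int\min(G_1,G_g)$ converges. With $Q_g=\log(G_g/G_1)$, the sum $\sum_gf_ge^{Q_g}$ tends to zero in probability under $G_1$. For $t\ge1$,
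$$E_{G_1}\min(1,|f_g|e^{Q_g})\le t\,o_g+1/t.$$
We may therefore discard the terms with $o_g\to0$.

The remaining $f_g$ are bounded in $L^2(G_1)$, by equivalence of norms. So are the $Q_g$, by (P3), because $\min(G_1,G_g)$ gives mass at most $2e^{-t}$ to $\{|Q_g|>t\}$.

Moreover, $\mathrm{Var}_{G_1}(Q_g-Q_{g'})$ is bounded below for $g\ne g'$. Otherwise, along a subsequence, $\log(G_g/G_{g'})$ minus a constant would tend to zero in probability under both $G_g$ and $G_{g'}$. This would force $H(G_g,G_{g'})\to0$.

Standardize $G_1$ and put $Y_t=Y\cos t+Y'\sin t$, with $Y,Y'$ independent and standard normal. The functions $f_g(Y_t)$ and $Q_g(Y_t)$ are random trigonometric polynomials of bounded degree. Their coefficients have bounded fourth moments. Along a subsequence they converge jointly in law, say to $f_g^\infty$ and $Q_g^\infty$. Then $E f_1^\infty(0)^2=1$, and almost surely
$$\sum_gf^\infty_g(t)e^{Q^\infty_g(t)}=0\quad\text{for all }t.$$
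Applying (P3) to the increment between $t=0$ and $t=\pi/2$ shows that $Q_g^\infty-Q_{g'}^\infty$ is almost surely nonconstant.

Such exponentials are linearly independent over the rational functions of $e^{it}$. Indeed, divide a shortest relation by one of its terms and differentiate. The shorter relation must be trivial, so some $e^{Q_g^\infty-Q_{g'}^\infty}$ is rational, which is impossible. Hence $f_1^\infty=0$ almost surely, a contradiction. ∎

**Lemma 3.** *Let $F=\sum_{j=1}^{2K}x_je^{q_j}$, with real $x_j$ and $\|q_j\|\le\rho$. If $\rho$ is small enough in terms of $K$, the homogeneous parts $F_u$ of $F$ satisfy*
$$\sum_{u>D}2^u\|F_u\|\le C_K\,\rho\,\|[F]_{\le D}\|.$$

*Proof.* Put $\mathcal D_j=\partial_t-\mu_j^Tz-t\,z^TA_jz$. It acts on $f(t)e^{q_j(tz)}$ by differentiating the polynomial $f$. On $f(t)e^{q_i(tz)}$ it raises the degree of $f$ by at most one. Therefore $\mathcal D_{2K}^{2^{2K-1}}\cdots\mathcal D_2^2\mathcal D_1$ annihilates $F(tz)$.

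This operator has order $N=D-1$ and can be written as
$$\partial_t^N+\sum_{i<N,\ i+l\le N}R_{il}(z)\,t^l\partial_t^i.$$
Here $R_{il}$ is homogeneous of degree $k=N-i+l\ge1$, and $\|R_{il}\|\le C_K\rho$. For $u\ge N$, the coefficient of $t^{u-N}$ gives
$$u(u-1)\cdots(u-N+1)F_u=-\sum_{i,l}(u-k)\cdots(u-k-i+1)R_{il}F_{u-k},$$
where parts of negative degree are zero.

By (P1), $\|R_{il}F_{u-k}\|\le u^{k/2}\|R_{il}\|\|F_{u-k}\|$. Since $i+k/2\le N$, we obtain
$$\|F_u\|\le C_K\rho\sum_{k=1}^{2N}\|F_{u-k}\|.$$
Multiply by $2^u$ and sum over $N\le u\le U$. For small $\rho$, the terms of degree at least $N$ on the right can be absorbed on the left. Then let $U\to\infty$. ∎

**Lemma 4.** *There is $\Lambda=\Lambda(K,a,\sigma)$ such that*
$$\Lambda^{-1}\|F\|\le|||F|||\le\Lambda\|F\|,\qquad\|x^T\psi\|_{16}\le\Lambda|x|. \tag{4}$$
*If $\rho$ is small enough in terms of $K,a,\sigma,\theta$, then all $M,M'\in\mathcal N(\rho)\cup\{B\}$ satisfy $\|M/B-1\|_4\le C\rho$. Furthermore, with $b=E_M\psi-E_{M'}\psi$,*
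$$|b-L(\Phi(M)-\Phi(M'))|\le\theta|b|, \tag{5}$$
$$\big\|\sqrt M-\sqrt{M'}-\tfrac12b^T\psi\sqrt B\big\|_{L^2}\le\theta|b|. \tag{6}$$

*Proof.* Since $G_g/B\le2/a$, we have $\|fG_g/B\|_r\le(2/a)\|f\|_{L^r(G_g)}$. Together with (P2), this gives $\|\iota F\|_{16}\le C\|F\|$. Lemma 2 gives $\|\iota F\|_1\ge c\|F\|$. This proves (4).

Put $u=(M-M')/B$ and $v=\iota(\Phi(M)-\Phi(M'))$. Applying Lemma 3 and (P2) in each group yields
$$\|u-v\|_4\le C\rho\|v\|_2.$$
Taking $M'=B$ gives the bound on $M/B-1$. Since $b^T\psi$ is the orthogonal projection of $u$ on the span of $\psi$, (5) follows.

Next write $M=\sum_gf_gG_g$. Then $M/B$ is a convex combination of the $f_g/W_g$, with coefficients $W_gG_g/B$. By Jensen's inequality and (P2),
$$E_B(B/M)^4\le\sum_gW_gE_{G_g}(W_g/f_g)^4\le2a^{-4}.$$
With $s=\sqrt{M/B}$ and $s'=\sqrt{M'/B}$, we have
$$2(s-s')-u=u\,\frac{2-s-s'}{s+s'}.$$
Use Hölder's inequality with exponents $4,8,8$, together with $(s-1)^2\le|s^2-1|$. The right side then has $L^2(B)$ norm at most $C\sqrt\rho\,\|u\|_4\le C\sqrt\rho\,|b|$. This proves (6). ∎

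### 3.3 The weights

For $M^*\in\mathcal N(\rho)$, write
$$e=\sqrt P-\sqrt{M^*},\qquad\eta=\|e\|_{L^2},\qquad b^*=2\int e\,\psi\sqrt B.$$
The functions $\psi_i\sqrt B$ are orthonormal, so $|b^*|\le2\eta$. The next lemma shows that the weighted mean estimates $b^*$ with an error much smaller than $\eta$.

**Lemma 5.** *Let $\rho,\eta,\varepsilon$ be small enough in terms of $K,a,\sigma,\theta$, and let $n\ge Cd^4\varepsilon^{-5}$. With probability at least $1-\varepsilon$,*
$$|\bar\psi-E_{M^*}\psi-b^*|=O(\theta\eta+\varepsilon).$$

*Proof.* Put $P^\circ=\min(P,4M^*)$. Considering separately the sets where $P\le4M^*$ and $P>4M^*$ gives
$$P-P^\circ\le4e^2,\qquad|P^\circ-M^*|\le3|e|\sqrt{M^*},$$
$$|P^\circ-M^*-2e\sqrt{M^*}|\le2|e|^{3/2}(M^*)^{1/4}.$$
Let $v=x^T\psi$ with $|x|=1$. By Lemma 4, $E_{M^*}v^8\le C$. Hölder's inequality and Lemma 4 now give
$$\Big|\int v^2P^\circ-1\Big|\le C(\eta+\rho),\qquad\Big|\int vP^\circ-E_{M^*}v-x^Tb^*\Big|\le C(\sqrt\eta+\rho)\eta. \tag{7}$$

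For the analysis only, draw independent marks $\xi_i\in\{0,1\}$ with $\Pr(\xi_i=1\mid y_i)=(P^\circ/P)(y_i)$. Write $P_n$ for the sample average. By Chebyshev's inequality, the following hold with probability at least $1-\varepsilon$:

- $P_n(1-\xi)\le4\eta^2+\varepsilon^2$;
- the tensors $P_n(\xi\psi^{\otimes k})$, for $k=1,2,4$, are within $\varepsilon$ of $\int\psi^{\otimes k}P^\circ$ in Frobenius norm.

Thus $|P_n(\xi v^2)-1|\le\theta^2/2$ and $P_n(\xi v^4)\le C$, simultaneously for all unit $x$. In particular, $\xi$ satisfies (3). Hence $P_n(1-w)\le\kappa:=4\eta^2+2\varepsilon^2$.

Decompose $w=\xi-\xi(1-w)+w(1-\xi)$. By Hölder's inequality,
$$P_n(\xi(1-w)|v|)\le C\kappa^{3/4},\qquad P_n(\xi(1-w)v^2)\le C\kappa^{1/2}.$$
Constraint (3) then gives $P_n(w(1-\xi)v^2)\le\frac32\theta^2+C\kappa^{1/2}\le2\theta^2$. By the Cauchy–Schwarz inequality, $P_n(w(1-\xi)|v|)\le\theta\sqrt{2\kappa}$. Combining these bounds with (7) proves the lemma. ∎

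The proof also bounds the empirical downweighting level by $4\eta^2+2\varepsilon^2$. In particular, it is negligible when the model is correct.

### 3.4 The fitting step

It remains to match the weighted moments by an actual mixture. Linearization in the parameters fails here, because nearby components can cancel to high order. Instead, we search a tree of polynomial size whose moves are read from the current residual.

**Proposition 1.** *Let $\theta\le1$ and $C_1=5\sqrt K/\theta$, and let $C_1\rho$ be below an absolute constant. Given $T\in\mathcal F^m$ with $|||T|||\le C$, one can compute $M'\in\mathcal N(C_1\rho)$ in time $p^{C_K}\varepsilon^{-C}$ such that, for each fixed $M^*\in\mathcal N(\rho)$,*
$$|||\Phi(M')-T|||\le(1+9\theta)\,|||\Phi(M^*)-T|||+\varepsilon$$
*with probability at least $1-\varepsilon$.*

*Proof.* Constants may depend on $K,a,\Lambda,\theta,\rho$. We build a list of candidates and return the best one in $\mathcal N(C_1\rho)$. To *guess* a quantity means to try all values in a grid.

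Guess the number of components of $M^*$, still written $K$, and their groups. Guess their probabilities in a $c\varepsilon$-net of the admissible values. Now regard $\Phi$ as a function of $q=(q_1,\dots,q_K)$, and let $q^*$ be the parameters of $M^*$. Guess $\zeta\ge\varepsilon/10$ such that
$$|||\Phi(q^*)-T|||\le\zeta\le(1+\theta)|||\Phi(M^*)-T|||+\varepsilon/5.$$

Put $\lambda=\theta\zeta/(\rho\sqrt K)$, $\Psi(q)=(\Phi(q),\lambda q_1,\dots,\lambda q_K)$ and $T^\circ=(T,0)$. Extend $|||\cdot|||$ to $\mathcal F^{m+K}$ as an orthogonal sum. Then $|||\Psi(q^*)-T^\circ|||\le(1+\theta)\zeta$. Call $q$ *good* if
$$|||\Psi(q)-T^\circ|||\le(1+4\theta)\zeta.$$
A good $q$ has $\|q_j\|\le5\zeta/\lambda=C_1\rho$. It is therefore enough to put a good $q$ in the list.

*Step 1: splitting the covariances.* Write $q_j^*=\mu_j^Tz+z^TA_jz/2$ and $c_j=\pi_j[e^{q_j^*}]_{\le D-2}$. Differentiating twice gives
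$$\nabla^2\Phi_g(q^*)(z)=\sum_{j\in g}c_j(z)A_j+R_g(z). \tag{8}$$
For each $z$, the matrix $R_g(z)$ is a linear combination of outer products of the vectors $\mu_j$ and $A_jz$.

Draw standard complex Gaussian vectors $Z_1,\dots,Z_s$, with $s$ a large constant. With probability at least $1/2$, for every $g$,
$$\sum_i\|\nabla^2T_g(Z_i)\|_F^2\le C,\qquad\sum_i\|\nabla^2(T_g-\Phi_g(q^*))(Z_i)\|_F^2\le C\zeta^2,$$
and $\|f\|^2\le(2/s)\sum_i|f(Z_i)|^2$ for all $f$ in the real span of the $c_j$. The first two bounds follow from (P1) and Markov's inequality. The last follows from Chebyshev's inequality for a Gram matrix of order at most $K$, since fourth moments are bounded by (P2). We repeat the construction $C\log(1/\varepsilon)$ times and assume that this event holds.

Form a matrix whose columns are the vectorized real and imaginary parts of all $\nabla^2T_g(Z_i)$, $R_g(Z_i)$ and $\mu_j\mu_j^T$. Let $\Pi$ project on its left singular vectors with singular value at least $\zeta$. Then $I-\Pi$ maps each column to a matrix of norm at most $\zeta$. Also, $\Pi A_j$ is a combination of the columns with coefficients at most $C/\zeta$.

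Put $\Delta_j=(I-\Pi)A_j$. Applying $I-\Pi$ to (8) at the points $Z_i$ gives $\sum_i\|\sum_{j\in g}c_j(Z_i)\Delta_j\|_F^2\le C\zeta^2$. Using the sampling inequality entry by entry,
$$\Big\|\sum_{j\in g}c_j\otimes\Delta_j\Big\|\le C\zeta. \tag{9}$$
The quadratic part of $c_j$ is $\pi_jz^T(A_j+\mu_j\mu_j^T)z/2$. Keep only this part in (9), and apply $I-\Pi$ to the first factor. This gives $\|\sum_{j\in g}\pi_j\Delta_j\otimes\Delta_j\|\le C\zeta$. The summands are positive semidefinite and $\pi_j\ge a$, so
$$\|\Delta_j\|^2\le C\zeta. \tag{10}$$

From now on, $\Delta_j$ denotes the quadratic form $z^T\Delta_jz/2$. Define a Euclidean norm on $\mathbb R^K$ by
$$\nu(x)^2=\sum_g\Big\|\sum_{j\in g}x_jc_j\Big\|^2+\zeta|x|^2.$$
Put $\nu(\Delta)^2=\sum_h\nu\big((\langle\Delta_j,h\rangle)_j\big)^2$, where $h$ runs over any orthonormal basis of the quadratic forms. By (9) and (10), $\nu(\Delta)\le C\zeta$.

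Let $\ell=(\ell_1,\dots,\ell_R)$ be an orthonormal basis of the span of the $\mu_j$ and the real and imaginary parts of the $A_jZ_i$. Then $R\le K(2s+1)$. Identifying vectors with linear forms, we have
$$q_j^*=f_j(\ell)+Q_j+\Delta_j.$$
Here $f_j$ is a polynomial of degree at most two in $R$ variables, without constant term. The form $Q_j$ is a combination of the real and imaginary parts of the known matrices $\nabla^2T_g(Z_i)$. Both $f_j$ and $Q_j$ are described by boundedly many coefficients of size at most $C/\zeta$.

Guess $R$ and these coefficients, with mesh $c\zeta$. Keep the same symbols for the rounded objects, and put
$$q^\circ=f(\ell)+Q+\Delta. \tag{11}$$
Since $\Psi$ is Lipschitz on bounded sets, $|||\Psi(q^\circ)-T^\circ|||\le(1+2\theta)\zeta$. Only $\ell$ and $\Delta$ remain unknown.

*Step 2: the residual.* A node of the search holds the forms $Q$, a $p\times R$ matrix $\bar\ell$, and a positive definite $R\times R$ matrix $S$. Its candidate is $q=f(\bar\ell)+Q$. For the analysis, put
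$$X=\ell-\bar\ell,\qquad\Gamma=X^TX+\tau^2I,\qquad\tau=c\zeta^2.$$
We follow a branch on which (11) holds with the same $q^\circ$, the quantity $\nu(\Delta)$ does not increase, and $\Gamma\preceq S\preceq2\Gamma$. At the root, $\bar\ell=0$ and $S=(1+\tau^2)I$.

Let $U$ be spanned by the left singular vectors of $X$ with singular value at least $\tau$. Write $\Pi_U$ for the projection on $U$, and put $\ell'=\bar\ell+\Pi_UX$. Then $\ell'$ is within $\tau$ of $\ell$. Decompose $r=T^\circ-\Psi(q)$ as $r_0+r_1+r_2$, where
$$r_1=\Psi(q^\circ)-\Psi(q^\circ-\Delta),\qquad r_2=\Psi(f(\ell')+Q)-\Psi(q).$$
The choice of $\tau$ ensures that $|||r_0|||\le(1+3\theta)\zeta$.

We can write $r_1=\sum_j\tilde c_j\Delta_j$. Here $\tilde c_j$ has the entry $\pi_j[e^{q_j^\circ}(1-e^{-\Delta_j})/\Delta_j]_{\le D-2}$ in the position of its group, the entry $\lambda$ in position $m+j$, and zeros elsewhere. Because $\|\Delta_j\|\le\nu(\Delta)/\sqrt\zeta$, this vector is within $C\sqrt\zeta$ of $c_j$ placed in the position of its group. Hence
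$$\Big\|\sum_jx_j\tilde c_j\Big\|\le C\nu(x). \tag{12}$$
It follows that $\Xi=\sum_j\tilde c_j\otimes\Delta_j$ and $r_1$ both have norm at most $C\zeta$.

Suppose that $q$ is not good. Let $\tilde r$ be the known vector for which $\langle\tilde r,\cdot\rangle$ is the $|||\cdot|||$-inner product with $r$. By (4), $\|\tilde r\|$ and $|||r|||$ are comparable. Therefore $\zeta\le C\|\tilde r\|$ and $\|r_2\|\le C\|\tilde r\|$. Furthermore,
$$\langle\tilde r,r_1+r_2\rangle\ge|||r|||\,\big(|||r|||-(1+3\theta)\zeta\big)\ge c\|\tilde r\|^2.$$
Thus either $\langle\tilde r,r_1\rangle\ge c\zeta\|\tilde r\|$ or $\langle\tilde r,r_2\rangle\ge c\|\tilde r\|^2$. In each case we find a move.

*Step 3: a quadratic move.* In the first case, apply the adjoint of multiplication to $\tilde r$. This gives a known tensor $\Theta$, whose second factor is the space of quadratic forms, with
$$\|\Theta\|\le C\|\tilde r\|,\qquad\langle\Theta,\Xi\rangle\ge c\zeta\|\tilde r\|.$$
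The tensor $\Xi$ has rank at most $K$, so its nuclear norm is at most $C\zeta$. The singular values of $\Theta$ after the first $k$ are at most $\|\Theta\|/\sqrt k$. For a large constant $k$, the first $k$ singular terms therefore account for at least half of the inner product.

Hence one of the first $k$ right singular vectors $h$ satisfies $\|\sum_j\langle\Delta_j,h\rangle\tilde c_j\|\ge c\zeta$. By (12), $\nu\big((\langle\Delta_j,h\rangle)_j\big)\ge c\zeta$. Guess $h$ among these vectors, and guess the numbers $\langle\Delta_j,h\rangle$ with a sufficiently fine mesh proportional to $\zeta$. Transfer the corresponding multiples of $h$ from $\Delta_j$ to $Q_j$.

This lowers $\nu(\Delta)^2$ by at least $c\zeta^2$. So the branch contains at most $C$ quadratic moves, each with at most $\varepsilon^{-C}$ choices.

*Step 4: a linear move.* In the second case, note that every entry of $r_2$ lies in the ideal generated by the linear forms in $U$. Take orthonormal coordinates adapted to $U$. Comparing monomials shows that the projection of $\tilde r$ on this ideal has squared norm at most $\mathrm{tr}(\Pi_U\mathcal I)$, where $\mathcal I_{ik}=\langle\partial_i\tilde r,\partial_k\tilde r\rangle$. Therefore
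$$\mathrm{tr}(\Pi_U\mathcal I)\ge c\|\tilde r\|^2,\qquad\mathrm{tr}\,\mathcal I\le D\|\tilde r\|^2.$$
Since $\dim U\le R$, one of a bounded number of leading unit eigenvectors $v$ of the known matrix $\mathcal I$ has $|\Pi_Uv|\ge c$.

Put $\beta=\Gamma^{-1/2}X^Tv$. The singular value decomposition of $X$ gives $|\Pi_Uv|^2/2\le|\beta|^2\le1$. If we replace $\bar\ell$ by $\bar\ell+vx^T$ and put $\beta'=\Gamma^{-1/2}x$, then
$$\Gamma_{\rm new}=\Gamma^{1/2}\big(I-\beta\beta^T+(\beta-\beta')(\beta-\beta')^T\big)\Gamma^{1/2}.$$
For $\beta'=\beta/2$, the middle factor is $I-\frac34\beta\beta^T$. So whenever $\beta'$ is within a small constant of $\beta/2$,
$$\det\Gamma_{\rm new}\le(1-c)\det\Gamma,\qquad\Gamma/5\preceq\Gamma_{\rm new}\preceq2\Gamma.$$

Because $\Gamma\preceq S\preceq2\Gamma$, we can take $x=S^{1/2}x'$ with $x'$ in a fixed finite net of the unit ball. Likewise, we can restore the invariant by taking $S_{\rm new}=S^{1/2}S'S^{1/2}$ with $S'$ in a fixed finite set of matrices. A linear move thus has only a bounded number of choices. Since $\det\Gamma\ge\tau^{2R}$ throughout, the branch contains at most $C\log(1/\varepsilon)$ linear moves.

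Quadratic moves leave $\Gamma$ unchanged, and linear moves leave $\Delta$ unchanged. The branch must therefore reach a good candidate within both limits. We explore all sequences of moves that respect these limits. There are at most $\varepsilon^{-C}$ of them, and each move costs $p^{C_K}$ operations. ∎

## 4 Robustness and efficiency

**Theorem 1.** *Fix $K\ge1$ and $a,\gamma\in(0,1]$. There are $\eta_0>0$ and $C$, depending only on $K,a,\gamma$, and an algorithm with the following property. Given $\varepsilon\in(0,1/2)$ and $p^{C_K}\varepsilon^{-C}$ independent observations from any distribution $P$ on $\mathbb R^p$, it runs in time $p^{C_K}\varepsilon^{-C}$ and returns $\hat M\in\mathcal M_{K,a}$. For each fixed $M^*\in\mathcal M_{K,a}$ with $H(P,M^*)\le\eta_0$, with probability at least $1-\varepsilon$,*
$$H(P,\hat M)\le(1+\gamma)H(P,M^*)+\varepsilon.$$

*Proof.* Let $\theta$ be a small absolute multiple of $\gamma$. For each $\sigma$, choose $\rho(\sigma)$ so small that Lemma 4 holds with radius $C_1\rho(\sigma)$, and that Lemma 5 and Proposition 1 hold with radius $\rho(\sigma)$. Apply Lemma 1 to this function. Choose $\eta_0$ so that (2) and Lemma 5 apply for each of the finitely many values of $\sigma$. We may assume that $\varepsilon$ is below any required constant.

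Put $J(M)=|E_M\psi-\bar\psi|$. Constraint (3) gives $|\bar\psi|\le2$, so $J$ and the targets $T_t$ are bounded. By (5), every $M\in\mathcal N(C_1\rho)$ satisfies
$$\big|\,|||\Phi(M)-T_t|||-J(M)\big|\le\theta\,(J(M)+J(M_t)).$$
Proposition 1 therefore gives
$$J(M_{t+1})\le(1+O(\theta))J(M^*)+O(\theta)J(M_t)+2\varepsilon.$$
After the prescribed number of iterations,
$$J(\hat M)\le(1+O(\theta))J(M^*)+O(\varepsilon).$$

Use the notation of Section 3.3, and put $b=E_{\hat M}\psi-E_{M^*}\psi$. Lemma 5, applied twice, gives
$$|b-b^*|\le J(\hat M)+O(\theta\eta+\varepsilon)\le|b^*|+O(\theta\eta+\varepsilon).$$
In particular, $|b|=O(\eta+\varepsilon)$. By orthonormality of the $\psi_i\sqrt B$,
$$\big\|e-\tfrac12b^T\psi\sqrt B\big\|_{L^2}^2=\Big(\eta^2-\tfrac14|b^*|^2\Big)+\tfrac14|b-b^*|^2.$$
The norm on the left is therefore at most $\eta+O(\theta\eta+\varepsilon)$. By (6), replacing $\frac12b^T\psi\sqrt B$ by $\sqrt{\hat M}-\sqrt{M^*}$ costs at most $\theta|b|$. Hence
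$$H(P,\hat M)\le(1+O(\theta))\eta+O(\varepsilon).$$

The total failure probability is $O(\varepsilon\log(1/\varepsilon))$. Running the algorithm with a fixed power of $\varepsilon$ completes the proof. ∎

Taking $M^*$ close to the infimum gives (1). Since $H\le\sqrt2$, the same estimator attains a constant factor, depending only on $K,a,\gamma$, for every $P$.

### 4.1 Other disparities

Weighted likelihood is indexed by a residual adjustment function $A(\delta)$, $\delta\ge-1$. The corresponding disparity (Lindsay, 1994) can be written as
$$\mathrm D_A(P,M)=\int F_A(\sqrt P,\sqrt M),\qquad F_A(s,t)=\int_t^s2u\,A(s^2/u^2-1)\,du.$$
Assume that $A$ is finite and nondecreasing, and that $A(\delta)/\sqrt\delta$ is bounded as $\delta\to\infty$. Assume also that $A$ is twice continuously differentiable near zero, with $A(0)=0$ and $A'(0)=1$. This covers the symmetric chi-square, the power divergences $\tau((1+\delta)^{1/\tau}-1)$ with $2\le\tau<\infty$, and the generalized Kullback–Leibler family $\log(1+\tau\delta)/\tau$ with $0<\tau<1$.

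**Corollary 1.** *With constants depending also on $A$, Theorem 1 holds with the conclusion*
$$\mathrm D_A(P,\hat M)\le(1+\gamma)\mathrm D_A(P,M^*)+\varepsilon.$$

*Proof.* Since $|A(\delta)|\ge c\min(1,|\delta|)$, we have $\mathrm D_A\ge c_AH^2$. Put $R(s,t)=F_A(s,t)-2(s-t)^2$. Comparing $A$ with $2(\sqrt{1+\delta}-1)$ gives
$$|\partial_tR|\le C_A|s-t|\min(1,|s-t|/t).$$
Let $g=\sqrt{\hat M}-\sqrt{M^*}$, $u=|e|+|g|$ and $\chi=\min(1,2u/\sqrt{M^*})$. Then $\|u\|_{L^2}=O(\eta+\varepsilon)$, and
$$|R(\sqrt P,\sqrt{\hat M})-R(\sqrt P,\sqrt{M^*})|\le C_A\,u\,|g|\chi.$$
By Lemma 4, $\|\chi\|_4^4\le4\|u\|_{L^2}^2+C\rho$. So (4) and (6) give $\|g\chi\|_{L^2}\le2\theta|b|$ once $\rho,\eta_0,\varepsilon$ are small. Consequently,
$$\mathrm D_A(P,\hat M)-\mathrm D_A(P,M^*)\le2H^2(P,\hat M)-2\eta^2+C_A\theta(\eta+\varepsilon)^2.$$
The right side is at most $C_A(\theta\eta^2+\varepsilon)$. Choose $\theta$ small and adjust $\varepsilon$. ∎

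### 4.2 Classification

When the clusters are distinct, their error is linear in the misspecification.

**Corollary 2.** *In Theorem 1, suppose that $M^*$ has exactly $K$ components $G_j^*$, at pairwise distance at least $\sigma$. Then, after relabeling,*
$$|\hat\pi_j-\pi_j^*|+H(\hat G_j,G_j^*)\le C(K,a,\sigma)\,(H(P,M^*)+\varepsilon)$$
*whenever the right side is less than one.*

*Proof.* Take $B=M^*$ as the reference mixture. We claim that, for each $\rho$, every $\hat M\in\mathcal M_{K,a}$ close enough to $M^*$ lies in $\mathcal N(\rho)$, uniformly in $p$.

Otherwise, take a sequence of counterexamples with $H(\hat M,M^*)\to0$. Pass to a subsequence along which all probabilities and all distances between components converge. Merge the components whose distance tends to zero. By Lemma 2, applied to constant polynomials, the net probability of each class tends to zero. Each of the $K$ true components is thus approached by exactly one fitted component, with the same limiting probability. This is a contradiction.

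Lemma 4 now gives $\|\Phi(\hat M)-\Phi(M^*)\|\le CH(\hat M,M^*)$. The $j$th entry of this difference is $[\hat\pi_je^{\hat q_j}]_{\le D}-\pi_j^*$. Its terms of degrees zero, one and two bound $|\hat\pi_j-\pi_j^*|$ and $\|\hat q_j\|$. Apply (P2) and Theorem 1. ∎

The joint laws of observation and label under $\hat M$ and $M^*$ are then close in total variation. Hence the fitted maximum a posteriori rule has excess error at most $C(H(P,M^*)+\varepsilon)$ on data from $M^*$.

### 4.3 Efficiency

Fix $p$. Let $\varepsilon_n=n^{-c}$, with $c<1/2$ so small that Theorem 1 applies with accuracy $\varepsilon_n^2$. Starting from $\hat M$, take $\lceil\log n\rceil$ Newton–Raphson steps on the ordinary log-likelihood. Accept the result if it is a mixture whose probabilities and components are within $\varepsilon_n$ of those of $\hat M$, in absolute value and in $H$ respectively. Otherwise keep $\hat M$.

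**Corollary 3.** *The corrected estimator satisfies the inequality of Theorem 1 with additive error $C\varepsilon_n$. If $P\in\mathcal M_{K,a}$ has $K$ distinct components, it is asymptotically normal with covariance equal to the inverse Fisher information.*

*Proof.* An accepted correction moves the mixture by at most $C\varepsilon_n$ in Hellinger distance. This proves the first claim.

At the model, Corollary 2 places the starting parameters within $C\varepsilon_n^2$ of the true ones, with probability tending to one. The Fisher information is nonsingular by Lemma 2, since each score has the form $\sum_jf_jG_j^*/M^*$ with quadratic $f_j$. With probability tending to one, the average log-likelihood is therefore strongly concave, with bounded third derivatives, on a fixed neighborhood of the truth.

The iterates converge quadratically to the consistent root of the likelihood equation, which is $O_P(n^{-1/2})$ from the truth. The correction is thus accepted with probability tending to one. It differs from that root by $o_P(n^{-1/2})$. ∎

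## 5 An example with a small cluster

The $\rho$-estimators need no lower bound on the membership probabilities. We now show that efficient statistical query algorithms do. Such an algorithm accesses $P$ only through expectations of functions bounded by one, each returned up to a tolerance.

We use Theorem 1.5 of Diakonikolas, Kane, Ren and Sun (2023). Let $f$ be a univariate distribution whose first $k$ moments are those of $N(0,1)$, with $k$ even. Let $P_v$ equal $f$ along a uniformly random direction $v$, and be an independent standard normal on its complement. For large $p$, distinguishing $P_v$ from $N(0,I_p)$ with probability $2/3$ requires a tolerance at most $C_kp^{-k/16}$ or $2^{p^{\Omega(1)}}$ queries. The moment correction below follows Diakonikolas, Kane and Stewart (2017).

**Theorem 2.** *For every $\gamma>0$ and even $k$, there are arbitrarily small $\eta>0$ such that the following holds for all large $p$. Suppose that a statistical query algorithm returns, with probability at least $2/3$, a distribution within Hellinger distance $\eta^{1/2+\gamma}$ of $P$ whenever $P$ is within $\eta$ of a mixture of two Gaussians with identity covariance. Then it uses a tolerance at most $C_kp^{-k/16}$ or makes $2^{p^{\Omega(1)}}$ queries.*

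*Proof.* For small $w>0$, put $\mu=4\sqrt{\log(1/w)}$ and
$$f_0=(1-w)N(0,1)+wN(\mu,1).$$
Its moments up to order $k$ differ from those of $N(0,1)$ by at most $C_kw\mu^k$. The moment matrix of $[-1,1]$ is invertible. So there is a polynomial $g$, bounded by $C_kw\mu^k$ on $[-1,1]$, such that $f=f_0+g\mathbf 1_{[-1,1]}$ has the standard normal moments of orders $0,\dots,k$.

For small $w$, this $f$ is a density and $H(f,f_0)\le\eta:=C_kw\mu^k$. Thus $P_v$ is within $\eta$ of a mixture of the stated form.

The half-line $(\mu/2,\infty)$ has probability at least $w/2$ under $f$, and at most $w^2$ under $N(0,1)$. Hence $H(P_v,N(0,I_p))\ge\sqrt w/2$. For small $w$, we have $\eta^{1/2+\gamma}<\sqrt w/5$. The output of the algorithm therefore distinguishes $P_v$ from $N(0,I_p)$. ∎

Since $k$ is arbitrary, no such algorithm with a fixed polynomial dependence on $p$ attains a constant factor for unrestricted probabilities. The hidden cluster has probability $\eta/\mathrm{polylog}(1/\eta)$. This is far above the mass $\eta^2$ that the misspecification could account for.

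## 6 Conclusions

Near the model, the minimum Hellinger distance fit of a Gaussian mixture can be approximated within any factor above one in polynomial time, in any dimension. The construction needs no density estimate and no knowledge of the contamination level. It also nearly minimizes the usual robust disparities, and it is compatible with full efficiency.

The algorithm establishes what is possible and is not meant for routine use. Its exponent in $p$ grows exponentially with $K$. The threshold $\eta_0$ is not explicit, because Lemma 2 is proved by compactness.

There is also a gap between the two theorems. Theorem 1 treats membership probabilities bounded below by a constant, while Theorem 2 rules out probabilities slightly smaller than $\eta$. The intermediate range remains open.
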